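\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\disc}{disc}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\begin{document}
\title[Irreducible factors of Gleason polynomials]{Irreducible factors of Gleason polynomials have almost full degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The roots of the Gleason polynomial $G_n$ are the parameters $c$ for which $0$ has exact period $n$ under $z^2+c$. Its degree is asymptotic to $2^{n-1}$, and it is conjectured to be irreducible over $\QQ$. We prove that every irreducible factor of $G_n$ has degree at least $2^{n-O(n^{3/4}\log n)}$. Thus the center of every hyperbolic component of the Mandelbrot set has the conjectured algebraic degree up to a subexponential factor. We also show that a proper factor of $G_n$ would have an unusually small discriminant. This reduces the conjecture, for large $n$, to a statement about discriminants of integer polynomials in which no dynamics appears. The proofs use the fact that, modulo $2$, rotating a critical cycle has the same effect as applying Frobenius.
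\end{abstract}

\maketitle

\section{Introduction}

Write $f_c(z)=z^2+c$ and $a_k(c)=f_c^k(0)$. The {\em Gleason polynomials} $G_n\in\ZZ[c]$ are defined by $a_n=\prod_{d\mid n}G_d$, so that $G_1=c$, $G_2=c+1$ and $G_3=c^3+2c^2+c+1$. The roots of $G_n$ are the {\em hyperbolic centers} of period $n$.

A well-known conjecture asserts that $G_n$ is irreducible over $\QQ$ for every $n$; see \cite{Milnor}, \cite[Question 9.8]{Trends}, \cite{BFKP} and \cite{BCLQ}. Doyle, Fili and Tobin have checked it by computer for $n\le 19$ (see \cite{Ramadas}), but it is not known for any infinite set of $n$ \cite{BG}. For strictly preperiodic critical orbits there are irreducibility results which rest on ramification at $2$ \cite{Goksel,BEK}. The discriminant of $G_n$ is odd, so those arguments do not apply to it.

\medskip

The reduction of $G_n$ modulo $2$ is well understood. Buff, Floyd, Koch and Parry \cite[Theorem 1.5]{BFKP} proved that its irreducible factors have degree $n$ or $n/2$, and that their number $\gamma_n\sim 2^{n-1}/n$ is also the number of real roots of $G_n$. Baker, Chen, Li and Qian \cite{BCLQ} explained this equality by matching both sets with binary necklaces.

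\begin{table}[ht]\caption{The degree of $G_n$ and its number of factors modulo $2$}
\centering
\begin{tabular}{c|cccccccccc}
\hline\hline
$n$&1&2&3&4&5&6&7&8&9&10\\ \hline
$\deg G_n$&1&1&3&6&15&27&63&120&252&495\\
$\gamma_n$&1&1&1&2&3&5&9&16&28&51\\ \hline
\end{tabular}
\end{table}

Over $\QQ$, this says only that $G_n$ has at most $\gamma_n$ irreducible factors, each of degree at least $n/2$. We show that the structure modulo $2$, combined with estimates in the complex plane, forces every factor to have degree $2^{n-o(n)}$.

\subsection{Statement of the main results}

Throughout, $\lg$ is the logarithm to base $2$.

\begin{thmA}\label{thm:main}
There is an effective absolute constant $C$ such that, for all $n\ge2$, every irreducible factor $A\in\QQ[c]$ of $G_n$ satisfies
\[
\deg A\ \ge\ 2^{\,n-Cn^{3/4}\log n}.
\]
In particular, $G_n$ has at most $2^{Cn^{3/4}\log n}$ irreducible factors.
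\end{thmA}

Since $\deg G_n\le 2^{n-1}$, the main term in the exponent is best possible. The same is true of the exponent in the following count.

\begin{corA}\label{cor:count}
The number of hyperbolic centers of degree at most $X$ over $\QQ$ is $X^{1+o(1)}$ as $X\to\infty$.
\end{corA}

We do not prove that $G_n$ is irreducible. Our second theorem describes what a counterexample would have to look like.

\begin{thmA}\label{thm:disc}
Let $A$ be a monic irreducible factor of $G_n$ of degree $N=\theta\deg G_n$, where $n\ge2$. Then
\[
\frac1N\lg|\disc A|\ \le\ \theta n+O(\sqrt n\log^2n),
\]
with an absolute implied constant.
\end{thmA}

Together, Theorems~\ref{thm:main} and~\ref{thm:disc} give $|\disc A|\le N^{(\theta+o(1))N}$.

\begin{corA}\label{cor:conditional}
Let $\delta>0$, and suppose that every monic irreducible integer polynomial of sufficiently large degree $N$ has discriminant of absolute value at least $N^{\delta N}$. Then $G_n$ has at most $1/\delta$ irreducible factors for all large $n$. If $\delta>1/2$, then $G_n$ is irreducible for all large $n$.
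\end{corA}

For $0<\delta<1$ we know neither a proof of this hypothesis nor a counterexample. Only Corollary~\ref{cor:conditional} depends on it.

\medskip

The following ingredients are taken from earlier work.
\begin{itemize}
\item The role of Frobenius in the dynamics of $z^2+c$ modulo $2$ is classical; see \cite{Morton,BFKP,BCLQ}. For the scalings $2z$ and $4c$, see \cite{Milnor}.
\item Playing a Frobenius congruence against an auxiliary polynomial is the method of Dobrowolski \cite{Dobrowolski}. The determinant in the proof of Theorem~\ref{thm:disc} is a form of Bost's slope method \cite{Bost}.
\item The energy inequality of \S\ref{sec:energy} is a variant of the one used by Favre and Rivera-Letelier \cite{FRL}.
\item The sum $T_n$ of \S\ref{sec:distortion} is the transversality sum studied by Tsujii \cite{Tsujii} and Levin \cite{Levin}. The estimates of that section are analogues, for Galois orbits, of results on harmonic measure due to Graczyk--\'Swi\c{a}tek \cite{GS} and Smirnov \cite{Smirnov}.
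\end{itemize}
The main new ingredient is the multiplicity inequality \eqref{eq:key} below.

\subsection{Frobenius clusters}\label{sec:outline}

Let $A$ be an irreducible factor of $G_n$ of degree $N$. For a root $\alpha$ of $A$ and $1\le j\le n$, consider the point
\[
P_j(\alpha)=(\alpha,a_j(\alpha))
\]
of the $(c,z)$-plane. In the coordinates
\[
x=z^2-z+c,\qquad y=2z,
\]
it reduces modulo $2$ to $(\alpha^{2^j},0)$. Advancing $j$ by one therefore has the same effect as applying Frobenius to $\alpha$, and the $nN$ points fall into $2$-adic clusters of size $n$.

Fix $1\le b<n$ and put $g=n-b$. Let $\|s\|$ be the maximum of a polynomial $s$, in absolute value, on the compact set
\[
\Omega=\{(c,z)\in\CC^2:\ |f_c^k(z)|\le3\text{ for }0\le k\le b\}.
\]
Let $s\in\ZZ[x,y]$ be nonzero, and let $m_j$ be its multiplicity at $P_j(\alpha)$. We will prove that
\begin{equation}\label{eq:key}
m_1+\dots+m_n\ \le\ \lg\|s\|+(n+E-\epsilon_j)\,m_j\qquad(1\le j\le n),
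\end{equation}
where $E=o(n)$ is an error term and
\[
\epsilon_j=\max\{0,\min(j,g-j)\}.
\]
The left side is a $2$-adic gain, and comes from the clusters. The term $nm_j$ is an archimedean loss. These two balance exactly. The saving $\epsilon_j$ occurs when the orbit segment $a_j,\dots,a_{j+b}$ misses the critical point.

If $N$ is much smaller than $2^b$, there is an $s$ of small norm for which all the $m_j$ are large. This contradicts \eqref{eq:key} once $\sum_j\epsilon_j=\lfloor g^2/4\rfloor$ is somewhat larger than $nE$.

\section{Background material}

From now on $A$ is a monic irreducible factor of $G_n$, and
\[
N=\deg A,\qquad \nu=\lg N.
\]
We write $\EE$ and $\PP$ for expectation and probability when $\alpha$ is chosen uniformly among the complex roots of $A$. If $\beta$ is a nonzero algebraic integer of $\QQ(\alpha)$, then $\EE\lg|\beta|\ge0$, with equality when $\beta$ is a unit.

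Constants implied by $\ll$ are absolute and effective. We may assume that $n$ is larger than any given absolute constant. The same then holds for $\nu$, because $N\ge n/2$ by the theorem of \cite{BFKP} quoted above. Note also that $\nu<n$.

\subsection{The critical orbit}

The polynomial $a_k$ is monic of degree $2^{k-1}$, and induction gives
\begin{equation}\label{eq:mod2}
a_k\equiv c+c^2+\dots+c^{2^{k-1}},\qquad a_k'\equiv1\pmod 2\qquad(k\ge1).
\end{equation}

\begin{lemma}\label{lem:basic}
Let $\alpha\in\CC$ be a root of $G_n$.
\begin{enumerate}
\item If $c\in\CC$ and $|a_m(c)|\le2$, then $|a_k(c)|\le2$ for all $k\le m$. In particular, $|a_k(\alpha)|\le2$ for all $k$.
\item If $|c-\alpha|\le6^{-m}$ and $|z-a_j(\alpha)|\le6^{-m}$, then $|f_c^k(z)-a_{j+k}(\alpha)|\le6^{k-m}$ for $0\le k\le m$.
\item For $1\le k<n$, the number $a_k(\alpha)$ is an algebraic unit.
\end{enumerate}
\end{lemma}

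\begin{proof}
For (1), if $|c|>2$ then $|a_k(c)|\ge|c|$ for all $k\ge1$. If $|c|\le2$, then $|z|>2$ implies $|f_c(z)|>2$.

For (2), the distances $d_k$ in question satisfy $d_{k+1}\le(4+d_k)d_k+6^{-m}$.

For (3) we use a standard argument (cf.~\cite{MS}). Multiply the identities
\begin{equation}\label{eq:telescope}
a_{i+k+1}-a_{i+1}=(a_{i+k}-a_i)(a_{i+k}+a_i)
\end{equation}
over $0\le i<n$ and evaluate at $\alpha$. This gives $\prod_i(a_{i+k}+a_i)=1$, and the factor with $i=0$ is $a_k$.
\end{proof}

\subsection{An energy inequality}\label{sec:energy}

For a monic $F\in\CC[z]$ of degree $d$, let $\omega_F$ be the probability measure with density $|F'|^2/(\pi d)$ on the set $\{|F|\le1\}$. Its potential at $z$ is the average of $d^{-1}\log|F(z)-w|$ over the unit disc $|w|\le1$. Hence
\begin{equation}\label{eq:potential}
-\frac1{2d}\le\int\log|z-\zeta|\,d\omega_F(\zeta)\le\frac{\log3}{d}\qquad\text{if }|F(z)|\le3.
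\end{equation}
Let $\sigma_{w,r}$ be the uniform probability measure on the circle with center $w$ and radius $r$.

\begin{lemma}\label{lem:energy}
Let $w_1,\dots,w_l\in\CC$ be distinct, and suppose that $|F|\le3$ on the circles of radius $r$ about them. Put $\sigma=\frac1l\sum_i\sigma_{w_i,r}$ and $\Delta=\prod_{i\ne k}|w_i-w_k|$. Then every real Lipschitz function $\phi$ on $\CC$ with compact support satisfies
\[
\Bigl|\int\phi\,d(\sigma-\omega_F)\Bigr|^2\le\Bigl(\frac3d+\frac{\log(1/r)}l-\frac{\log\Delta}{l^2}\Bigr)\cdot\frac1{2\pi}\int_\CC|\nabla\phi|^2.
\]
\end{lemma}

The proof is recalled in Appendix~\ref{sec:appendix}.

\subsection{Local coordinates and leading coefficients}\label{sec:coordinates}

Put $\tau_k=f_c^k(z)-z$. Then
\[
\tau_1=x,\qquad \tau_{k+1}=\tau_k^2+y\tau_k+x.
\]
So $\tau_k$ lies in $\ZZ[x,y]$, is monic of degree $2^{k-1}$ in $x$, and equals $a_k(x)$ when $y=0$.

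At $P_j(\alpha)$ we use the local coordinates
\[
t=c-\alpha,\qquad w=\tau_n.
\]
The critical cycle has multiplier $0$, and $a_{j+n}'(\alpha)=a_j'(\alpha)$ for $j\ge1$. Therefore
\begin{equation}\label{eq:dw}
dw=a_j'(\alpha)\,dc-dz\qquad\text{at }P_j(\alpha).
\end{equation}
It follows that each $s\in\ZZ[c,z]$ has an expansion $s=\sum s_{pq}t^pw^q$ at $P_j(\alpha)$ with $s_{pq}\in\ZZ[\alpha]$.

\begin{definition}\label{def:leading}
Let $s\in\ZZ[c,z]$ be nonzero. Its {\em multiplicity} $m_j$ at $P_j(\alpha)$ is the least $p+q$ with $s_{pq}\ne0$. Among the pairs attaining this minimum, the one with $q$ least is the {\em leading exponent} $(p,q)$, and $\beta_j=s_{pq}$ is the {\em leading coefficient}.
\end{definition}

Since $A$ is irreducible, $m_j$ and $(p,q)$ do not depend on the root $\alpha$. Changing $\alpha$ replaces $\beta_j$ by the corresponding conjugate.

\section{The estimate at the prime $2$}

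In this section we bound the leading coefficients from below. Let $\cO$ be the ring of integers of a finite extension of $\QQ_2$ in which $A$ splits, and let $\mathfrak m$ be its maximal ideal.

\begin{lemma}\label{lem:cluster}
Fix $j$ and a root $\alpha\in\cO$ of $A$. Let $u$ be the $x$-coordinate of $P_j(\alpha)$, and let $U$ be the set of points with $x\in u+\mathfrak m$ and $y\in\mathfrak m$.
\begin{enumerate}
\item The pair $(y,w)$ is a system of analytic coordinates on $U$, in which every element of $\cO[x,y]$ is given by a series in $\cO[[y,w]]$.
\item For each $1\le i\le n$, the set $U$ contains a point $P_i(\alpha_i)$ with $A(\alpha_i)=0$, where $\alpha_j=\alpha$. These points have coordinates $(y_i,0)$, with $y_1,\dots,y_n\in2\cO$ distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
At $(x,y)=(u,0)$ we have $w\in\mathfrak m$, and $\partial w/\partial x=a_n'(u)$ is a unit by \eqref{eq:mod2}. So $\cO[[y,x-u]]=\cO[[y,w]]$, which proves (1).

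For a root $\alpha'$ of $A$, the $x$-coordinate of $P_i(\alpha')$ is
\[
a_{i+1}(\alpha')-a_i(\alpha')\equiv(\alpha')^{2^i}\pmod{\mathfrak m}.
\]
Squaring permutes the reductions of the roots of $A$. Hence some root $\alpha_i$ satisfies $\alpha_i^{2^i}\equiv u$. The point $P_i(\alpha_i)$ has $y=2a_i(\alpha_i)$ and $w=0$. The $n$ points are distinct because $0$ has exact period $n$, so the $y_i$ are distinct by (1).
\end{proof}

\begin{example}
Let $n=4$, and let $\zeta\in\FF_{16}$ satisfy $\zeta^4=\zeta+1$. The cluster with $x\equiv\zeta$ consists of four points, whose coordinates $(c,z)$ reduce to
\[
(\zeta^2+1,\ \zeta^2+1),\quad(\zeta+1,\ \zeta^2+\zeta),\quad(\zeta^2,\ \zeta),\quad(\zeta,\ 0).
\]
Their parameters run through the roots of the factor $c^4+c+1$ of $G_4$ modulo $2$. The points are distinct modulo $2$ in the coordinates $(c,z)$, but coincide in the coordinates $(x,y)$.
\end{example}

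\begin{proposition}\label{prop:2adic}
Let $s\in\ZZ[x,y]$ be nonzero, with leading exponent $(p,q)$ at $P_j(\alpha)$. Then
\[
\EE\lg|\beta_j|\ \ge\ m_1+\dots+m_n-nq.
\]
\end{proposition}

\begin{proof}
Take any root $\alpha\in\cO$, and use Lemma~\ref{lem:cluster} to write $s=\sum_hS_h(y)w^h$ with $S_h\in\cO[[y]]$. The series $S_q$ vanishes at $y_i$ to order at least $e_i=\max(m_i-q,0)$. It is therefore divisible in $\cO[[y]]$ by $\prod_i(y-y_i)^{e_i}$. Since $e_j=p$, its $p$-th Taylor coefficient $\kappa$ at $y_j$ is divisible by $\prod_{i\ne j}2^{e_i}$.

By \eqref{eq:dw} we have $dy=2a_j'(\alpha)\,dt-2\,dw$. The lowest homogeneous part of $s$ is divisible by $w^q$, so $\beta_j=(2a_j'(\alpha))^p\kappa$. Thus $2^{e_1+\dots+e_n}$ divides $\beta_j$ in every $2$-adic embedding. The quotient is a nonzero algebraic integer, and the inequality follows.
\end{proof}

\section{The distortion of the critical orbit}\label{sec:distortion}

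Here we show that, for most complex roots of $A$, derivatives along the critical orbit grow like powers of $2$. For such a root $\alpha$ we abbreviate $a_k(\alpha)$ to $a_k$, and set
\[
\Lambda_k=\prod_{i=1}^{k-1}2a_i,\qquad T_k=\sum_{i=1}^k\frac1{\Lambda_i}\qquad(1\le k\le n).
\]
The recursion $a_{k+1}'=2a_ka_k'+1$ gives $a_k'=\Lambda_kT_k$. In particular $T_n\ne0$, by \eqref{eq:mod2}.

\begin{definition}
The {\em distortion} of $\alpha$ is the least number $B=B(\alpha)$ such that
\[
B^{-1}\le2^{-k}|\Lambda_k|\le B\quad(1\le k\le n)\qquad\text{and}\qquad|T_n|\ge B^{-1}.
\]
We put $\cE(\alpha)=5+8\min(\lg B,n)$ and $E=\EE\,\cE(\alpha)$.
\end{definition}

\begin{proposition}\label{prop:distortion}
We have $E\ll n\,\nu^{-1/2}\log^2\nu$.
\end{proposition}

The proof needs three lemmas. For an interval of integers $I\subseteq[1,n)$, define
\[
Y(I)=\max_{I'}\Bigl|\sum_{k\in I'}\lg|a_k|\Bigr|,
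\]
where $I'$ runs over the subintervals of $I$.

\begin{lemma}\label{lem:products}
If $I$ has at most $L$ elements, where $L\ge2$, then $\EE\,Y(I)\ll\sqrt L\log^2L$.
\end{lemma}

\begin{proof}
Choose $m$ with $L\le2^m<2L$, and put $F=f_\alpha^m$ and $r=6^{-m}$. By Lemma~\ref{lem:basic}(2), we have $|F|\le3$ within distance $r$ of each point of the critical cycle. Let
\[
\psi(z)=\log\max(|z|,r),\qquad X_k=\int\psi\,d\sigma_{a_k,r}.
\]
Subharmonicity gives $X_k\ge\log|a_k|$. Since $\psi$ is the potential of $\sigma_{0,r}$, we have $|\int\psi\,d\omega_F|\ll1/L$ by \eqref{eq:potential}.

Let $I'\subseteq I$ be an interval with $l$ elements. Apply Lemma~\ref{lem:energy} to the points $a_k$ with $k\in I'$ and to $\phi=\min(\psi-\log3,0)$. All the measures involved are supported in $|z|\le3$, and $\frac1{2\pi}\int|\nabla\phi|^2=\log(3/r)$. Moreover $\EE\log\Delta\ge0$, because $\Delta$ is the absolute value of a nonzero algebraic integer. We obtain
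\begin{equation}\label{eq:variance}
\EE\Bigl|\sum_{k\in I'}X_k\Bigr|^2\ll l\log^2L.
\end{equation}

We now use the dyadic argument of Rademacher and Menshov. Each subinterval of $I$ is a disjoint union of dyadic intervals, with at most two of each length. For a given length $l$, there are at most $L/l$ dyadic intervals in $I$. By \eqref{eq:variance} and Cauchy--Schwarz, the maximum of $|\sum X_k|$ over these intervals has expectation $\ll\sqrt L\log L$. Adding over the lengths gives
\[
\EE\max_{I'}\Bigl|\sum_{k\in I'}X_k\Bigr|\ll\sqrt L\log^2L.
\]

Replacing $X_k$ by $\log|a_k|$ changes each sum by at most $\sum_{k\in I}(X_k-\log|a_k|)$. As the $a_k$ are units, this error has expectation $\EE\sum_{k\in I}X_k\ll\sqrt L\log L$.
\end{proof}

\begin{lemma}\label{lem:derivative}
If $2\le k\le\nu/2$, then $\PP\bigl(|a_k'(\alpha)|\le2^{k/4}-1\bigr)\ll2^{-k/16}$.
\end{lemma}

\begin{proof}
This time we work in the parameter plane. Put $H=2^{k/4}$, $m=k+\lceil k/8\rceil$ and $F(c)=a_m(c)$. The function
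\[
\phi(c)=\min\Bigl(1,\ \log^+\frac{eH}{|a_k'(c)|}\Bigr)
\]
is Lipschitz with compact support, and $\frac1{2\pi}\int|\nabla\phi|^2=\deg a_k'\le2^k$.

On the support of $\omega_F$, Lemma~\ref{lem:basic}(1) gives $|c|\le2$ and $|a_m'(c)|\le4^{m-k}(|a_k'(c)|+1)$. From the density of $\omega_F$ we get
\[
\int\phi\,d\omega_F\ll2^{-m}\,16^{m-k}H^2\ll2^{-k/8}.
\]

Apply Lemma~\ref{lem:energy} to the $N$ roots of $A$, with $r=6^{-3m}$. Its hypothesis holds by Lemma~\ref{lem:basic}(2). Since $\Delta=|\disc A|\ge1$ and $N\ge4^k$, it gives
\[
\int\phi\,d\sigma\ll2^{-k/8}+\bigl(2^{k-m}+2^km/N\bigr)^{1/2}\ll2^{-k/16}.
\]

By Lemma~\ref{lem:basic}(2) and Cauchy's estimate, $|a_k''(c)|\le24\cdot6^{2m}$ for $|c-\alpha|\le r$. So $|a_k'(c)-a_k'(\alpha)|\le1$ on this disc. If $|a_k'(\alpha)|\le H-1$, then $\phi=1$ on the disc. The probability in question is therefore at most $\int\phi\,d\sigma$.
\end{proof}

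\begin{lemma}\label{lem:transversal}
If $2\le k\le\nu/2$, then $\PP(|T_n|<4^{-k})\ll k^{-1/2}\log^2k$.
\end{lemma}

\begin{proof}
We may assume that $k$ is large. Consider the roots $\alpha$ for which $|a_k'|>2^{k/4}-1$ and
\[
Y\bigl([k,k+L)\cap[1,n)\bigr)\le L/8\qquad\text{for }L=k,2k,4k,\dots.
\]
By Lemmas~\ref{lem:products} and~\ref{lem:derivative} and Markov's inequality, the other roots have total probability $\ll k^{-1/2}\log^2k$.

For $1\le l\le n-k$, one of the listed values of $L$ lies in $[l,k+2l]$. Hence the roots under consideration satisfy $|\Lambda_k/\Lambda_{k+l}|\le2^{k/8-3l/4}$, and so
\[
|\Lambda_kT_n|=\Bigl|a_k'+\sum_{l=1}^{n-k}\frac{\Lambda_k}{\Lambda_{k+l}}\Bigr|\ge2^{k/4}-1-2\cdot2^{k/8}\ge1.
\]
As $|\Lambda_k|\le4^k$, they have $|T_n|\ge4^{-k}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:distortion}]
By definition,
\[
\lg B\le1+Y([1,n))+\lg^+(1/|T_n|).
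\]
Lemma~\ref{lem:products} gives $\EE\,Y([1,n))\ll\sqrt n\log^2n$. This is $\ll n\nu^{-1/2}\log^2\nu$, since $\nu<n$ and $\nu$ is large. Lemma~\ref{lem:transversal} gives
\[
\EE\min\bigl(\lg^+(1/|T_n|),n\bigr)\ll1+\sum_{2\le k\le\nu/2}\frac{\log^2k}{\sqrt k}+\frac{n\log^2\nu}{\sqrt\nu}\ll\frac{n\log^2\nu}{\sqrt\nu}.\qedhere
\]
\end{proof}

\section{The estimate at infinity}

We next bound the leading coefficients from above. Fix a complex root $\alpha$ of $A$, with distortion $B$, and an index $1\le j\le n$. Write $P=P_j(\alpha)$. Vectors are measured in the maximum norm. From $a_k'=\Lambda_kT_k$ we have
\begin{equation}\label{eq:akprime}
|a_k'|\le B^22^k\qquad(1\le k\le n).
\end{equation}

\subsection{Perturbing the cycle}

Given $r=(r_k)_{k\in\ZZ/n\ZZ}$, consider the linear system
\begin{equation}\label{eq:linear}
\xi_k=2a_{k-1}\xi_{k-1}+\xi_*+r_k\qquad(k\in\ZZ/n\ZZ).
\end{equation}
Here $\xi_*$ represents a change in $c$, and $\xi_k$ a change in the $k$-th point of the cycle. Since $a_0=0$, there is a solution $\xi=\cR(r)$ with $\xi_n=0$. It is given, for $1\le k\le n$, by
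\begin{equation}\label{eq:solution}
\xi_*=-\frac1{T_n}\sum_{i=1}^n\frac{r_i}{\Lambda_i},\qquad
\xi_k=\Lambda_k\sum_{i=1}^k\frac{\xi_*+r_i}{\Lambda_i}=-\Lambda_k\sum_{i=k+1}^n\frac{\xi_*+r_i}{\Lambda_i}.
\end{equation}
The first and last formulas show that the linear map $\cR$ has norm at most $2B^4$. Put $\rho=1/(16B^4)$.

Let $I=\{j,j+1,\dots,j+b\}\subseteq\ZZ/n\ZZ$. We identify a tangent vector $v$ at $P$ with the tuple
\[
v_*=dc(v),\qquad v_{j+i}=d\bigl(f_c^i(z)\bigr)(v)\quad(0\le i\le b),
\]
and write $\|v\|$ for the norm of this tuple. The tuples which occur are the solutions of the homogeneous equations \eqref{eq:linear} indexed by $k\in I\setminus\{j\}$.

\begin{lemma}\label{lem:discs}
\begin{enumerate}
\item[]
\item There is a holomorphic map $\varphi$ from the ball $\|v\|<\rho$ into $\Omega$ with $\varphi(v)=P+v+O(\|v\|^2)$.
\item There is a holomorphic map $\chi$ from the disc $|\zeta|<2^{-n-\cE(\alpha)}$ into the curve $w=0$ with $\chi(0)=P$ and $t\circ\chi=\zeta+O(\zeta^2)$. On its image, $|t|\le1$ and $|z|\le3$.
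\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\xi$ be a tuple indexed by $\{*\}\cup I$. Put $Q(\xi)_k=\xi_{k-1}^2$ for $k\in I\setminus\{j\}$, and $Q(\xi)_k=0$ for all other $k$. Consider the map
\[
\xi\longmapsto v+\cR(Q(\xi)),
\]
in which the coordinates outside $\{*\}\cup I$ are discarded. It sends the ball $\|\xi\|\le2\rho$ into itself, with Lipschitz constant at most $2B^4\cdot4\rho=1/2$. Its fixed point is holomorphic in $v$ and equals $v+O(\|v\|^2)$. By \eqref{eq:linear}, the fixed point satisfies
\[
a_k+\xi_k=(a_{k-1}+\xi_{k-1})^2+\alpha+\xi_*\qquad(k\in I\setminus\{j\}).
\]
Since $|a_k+\xi_k|\le3$, the point $\varphi(v)=(\alpha+\xi_*,a_j+\xi_j)$ lies in $\Omega$.

For (2) we distinguish two cases.

\medskip
\textbf{Case 1:} $B\le2^n$. Repeat the argument above with all $n$ indices, putting $Q(\xi)_k=\xi_{k-1}^2$ for every $k$. In place of $v$ use the homogeneous solution $\zeta\cdot(1,a_1',\dots,a_n')$. The fixed point now describes a periodic orbit, so $w=0$. By \eqref{eq:akprime}, the construction works for $|\zeta|<2^{-n}/(16B^6)$.

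\medskip
\textbf{Case 2:} $B>2^n$. Put $R=6^{-n}$. By Lemma~\ref{lem:basic}(2) and the Schwarz lemma,
\[
|f_c^n(z)-a_j|\le|z-a_j|^2/R^2+2|t|/R\qquad\text{for }|t|,|z-a_j|\le R.
\]
If $|t|<R^3/16$, Rouch\'e's theorem shows that $f_c^n(z)-z$ has exactly one zero with $|z-a_j|<R^2/4$. This zero is holomorphic in $t$, and $R^3/16\ge2^{-9n-5}=2^{-n-\cE(\alpha)}$.
\end{proof}

\subsection{Bounding the leading coefficient}

\begin{proposition}\label{prop:arch}
Let $s\in\ZZ[c,z]$ be nonzero, with leading exponent $(p,q)$ at $P$. Then
\[
\lg|\beta_j|\ \le\ \lg\|s\|+np+(\cE(\alpha)-\epsilon_j)\,m_j.
\]
\end{proposition}

\begin{proof}
Write $m=m_j=p+q$. Let $s^*$ be the homogeneous part of degree $m$ of $s$ at $P$, regarded as a form on the tangent space.

\medskip
\textbf{Case 1:} $B\le2^n$. Cauchy's estimate for $s\circ\varphi$ gives
\begin{equation}\label{eq:cauchy}
|s^*(v)|\le\|s\|\,(\|v\|/\rho)^m.
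\end{equation}
We choose two tangent vectors. The first, $v_1$, has $dt(v_1)=1$ and $dw(v_1)=0$. By \eqref{eq:dw}, its coordinates are $1$ and the $a_k'$ for $k\in I$, with $k$ represented in $[1,n]$. So \eqref{eq:akprime} gives
\[
\|v_1\|\le B^22^{\min(j+b,n)}\le B^22^{n-\epsilon_j}.
\]

For the second, let $r_j=-1$, let all other $r_k$ vanish, and let $v_2$ be the restriction of $\xi=\cR(r)$ to $\{*\}\cup I$. This is a tangent vector. By \eqref{eq:solution} we have $\xi_j=a_j'\xi_*-1$, so $dw(v_2)=1$. The same formulas give
\begin{align*}
|\xi_*|&\le B^22^{-j},\\
|\xi_k|&\le B^2|\xi_*|\le B^42^{-j}&&(j\le k\le n),\\
|\xi_k|&=|a_k'\xi_*|\le B^42^{-g}&&(1\le k\le j-g).
\end{align*}
These ranges cover $I$, because $j+b-n=j-g$. Hence $\|v_2\|\le B^42^{-\epsilon_j}$.

By the minimality of $q$, the coefficient of $\zeta_1^p\zeta_2^q$ in $s^*(\zeta_1v_1+\zeta_2v_2)$ is $\beta_j$. Applying \eqref{eq:cauchy} on the torus $|\zeta_i|=1/\|v_i\|$, we find
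\[
|\beta_j|\le\|s\|\,(2/\rho)^m\|v_1\|^p\|v_2\|^q\le\|s\|\,(32B^8)^m\,2^{np-\epsilon_jm}.
\]

\medskip
\textbf{Case 2:} $B>2^n$. We have $|a_j'|\le4^n$. By \eqref{eq:dw} and Lemma~\ref{lem:basic}(2), the point $P+v$ lies in $\Omega$ whenever $|dt(v)|,|dw(v)|\le48^{-n}$. So $|\beta_j|\le\|s\|\,2^{6nm}$. This suffices, since $\cE(\alpha)-\epsilon_j\ge7n$.
\end{proof}

\section{The lower bound for the degree}

Averaging Proposition~\ref{prop:arch} over the complex roots of $A$ and comparing with Proposition~\ref{prop:2adic} proves \eqref{eq:key}. It remains to construct the polynomial $s$.

\begin{lemma}\label{lem:siegel}
Suppose that $2^b>48n^2N$. For every sufficiently large integer $J$, there is a nonzero $s\in\ZZ[x,y]$ with $\lg\|s\|\le8J$ and $m_j\ge J$ for all $j$.
\end{lemma}

\begin{proof}
Consider the $2^{b-1}J^2$ polynomials
\[
y^i\,\tau_b^l\prod_{k\in S}\tau_k\qquad\bigl(0\le i,l<J,\quad S\subseteq\{1,\dots,b-1\}\bigr).
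\]
They are linearly independent, because the products $\tau_b^l\prod_{k\in S}\tau_k$ are monic in $x$ of distinct degrees. Each is bounded by $6^{2J+b}$ on $\Omega$. For large $J$, any combination $s$ with coefficients at most $2^J$ in absolute value therefore has $\|s\|\le2^{8J}$.

Record the Taylor coefficients of order less than $J$ of such an integer combination, in the variables $c$ and $z$, at $P_1(\alpha),\dots,P_n(\alpha)$. These are at most $nJ^2$ elements of $\ZZ[\alpha]$. By Lemma~\ref{lem:basic}(2) and Cauchy's estimate, all their conjugates are bounded by $2^{8J}6^{nJ}\le H$, where $H=2^{11nJ}$.

Distinct elements of $\ZZ[\alpha]$ differ by at least $1$ in some complex embedding. Covering the disc of radius $H$ by squares of side $1/2$, we see that each Taylor coefficient takes at most $(4H+1)^{2N}\le2^{24nJN}$ values. So there are at most $2^{24n^2NJ^3}$ possible records.

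On the other hand, there are $2^{2^{b-1}J^3}$ combinations with integer coefficients in $[0,2^J)$. Two of them have the same record, and we take $s$ to be their difference.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $b$ be the least integer with $2^b>48n^2N$. Then $g=n-b=n-\nu+O(\log n)$, and we may assume that $g\ge1$. Take $s$ from Lemma~\ref{lem:siegel}, and put $M=m_1+\dots+m_n$. Then $\lg\|s\|\le8M/n$, so \eqref{eq:key} gives
\[
m_j\ \ge\ \frac{(1-8/n)\,M}{n+E-\epsilon_j}.
\]
The mean of the $\epsilon_j$ is $\lfloor g^2/4\rfloor/n$. Summing over $j$ and using the inequality between harmonic and arithmetic means, we get
\[
1\ \ge\ \frac{n-8}{n+E-\lfloor g^2/4\rfloor/n},\qquad\text{that is,}\qquad\lfloor g^2/4\rfloor\le n(E+8).
\]
By Proposition~\ref{prop:distortion},
\[
n-\nu\ \ll\ n\,\nu^{-1/4}\log\nu+\log n.
\]
Since $\nu\ge\lg(n/2)$, the right side is $o(n)$. Thus $\nu\ge n/2$ for large $n$. The same inequality then gives $n-\nu\ll n^{3/4}\log n$.
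\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
By Theorem~\ref{thm:main}, a center of degree at most $X$ has period at most $(1+o(1))\lg X$. There are at most $X^{1+o(1)}$ such centers. Conversely, if $X/2<2^{n-1}\le X$, then the $2^{n-1}$ distinct roots of $a_n$ all have degree at most $X$.
\end{proof}

\section{Complements}

\subsection{Discriminants and conditional irreducibility}

Theorem~\ref{thm:main} and Proposition~\ref{prop:distortion} show that
\begin{equation}\label{eq:E}
E\ll\sqrt n\log^2n.
\end{equation}
Let $D=\deg G_n$. The {\em dynatomic polynomial} $\Phi_n=\prod_{d\mid n}\tau_d^{\mu(n/d)}$ has degree $2D$ in $z$. It is irreducible in $\CC[c,z]$ by a theorem of Bousch \cite{Bousch}; see also \cite{BT}. Near each $P_j(\alpha)$, the curves $\Phi_n=0$ and $w=0$ coincide.

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Let $V$ be the space with basis $c^iz^l$, where $0\le i<k$ and $0\le l<2D$. Its dimension is $K=2Dk$. We will let $k\to\infty$, and in this proof the constants implied by $O$ may depend on $n$.

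Let $L$ be the splitting field of $A$. For each point $P_j(\alpha)$ and each {\em order} $p\ge0$, the coefficient $s\mapsto s_{p0}$ is a linear form on $V\otimes L$. These forms span the dual space, because $\Phi_n$ is irreducible and divides no nonzero element of $V\otimes L$. List them by increasing order, and keep those which are not in the span of their predecessors. We obtain forms $\ell_1,\dots,\ell_K$, with orders $p_r$ and attached roots $\alpha_r$.

Let $\mathcal D\in L^\times$ be their determinant on the basis $c^iz^l$. At most $nN$ of the forms have any given order, so
\[
\Sigma:=p_1+\dots+p_K\ \ge\ \frac{K^2}{2nN}-O(k).
\]

We estimate $\mathcal D$ at each place $v$ of $L$, normalizing $|\cdot|_v$ to extend the usual absolute value on $\QQ$. Given a basis of $V$, we can apply a unitary matrix (for $v$ archimedean) or a matrix in ${\rm GL}_K(\cO_v)$ (for $v$ finite) to obtain a basis $s_1,\dots,s_K$ with $\ell_i(s_r)=0$ for $i<r$. The determinant on the given basis then has absolute value $\prod_r|\ell_r(s_r)|_v$. By the choice of the forms, $s_r$ vanishes along $w=0$ to order at least $p_r$ at all $nN$ points.

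\medskip
\textbf{Case 1:} $v$ is finite and odd. We start from the basis $c^iz^l$. By \eqref{eq:telescope} with $n$ in place of $k$, the polynomial $a_{j+(p+1)n}-a_{j+pn}$ is divisible by $a_n^{p+1}$. So $w=O(t^{p+1})$ on the graph $z=a_{j+pn}(c)$ near each root of $A$.

Take $p=p_r$, and let $j$ be the index attached to $\ell_r$. The polynomial $s_r(c,a_{j+pn}(c))$ is then divisible by $A^p$ in $\cO_v[c]$. Its $p$-th Taylor coefficient at $\alpha_r$ is $\ell_r(s_r)$. Hence
\[
\lg|\mathcal D|_v\le\sum_rp_r\lg|A'(\alpha_r)|_v.
\]

\medskip
\textbf{Case 2:} $v$ lies over $2$. We start from the basis $(4c)^i(2z)^l$, which lies in $\ZZ[x,y]$ because $4c=4x+2y-y^2$. This multiplies $\mathcal D$ by $2^{Kk+O(k)}$. In the coordinates of Lemma~\ref{lem:cluster}, the restriction of $s_r$ to $w=0$ is divisible by $\prod_i(y-y_i)^{p_r}$. As in Proposition~\ref{prop:2adic}, it follows that $2^{np_r}$ divides $\ell_r(s_r)$. Hence
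\[
\lg|\mathcal D|_v\le Kk-n\Sigma+O(k).
\]
Note that $|A'(\alpha_r)|_v=1$ here, by \eqref{eq:mod2}.

\medskip
\textbf{Case 3:} $v$ is archimedean. Put $m=\lceil\lg n\rceil$. Write $i=i_0+2^{m-1}i_1$ with $0\le i_0<2^{m-1}$, and start from the basis $c^{i_0}a_m(c)^{i_1}z^l$. This change of basis is unitriangular.

Shrink the disc in Lemma~\ref{lem:discs}(2) by the factor $6^{-m}$. On the smaller disc, the Schwarz lemma gives $|t|\le6^{-m}$, and so $|a_m(c)|\le3$. Thus $s_r=O(k\,9^{k/n})$ there. Cauchy's estimate gives
\[
\lg|\mathcal D|_v\le\frac{4Kk}n+\sum_rp_r\bigl(n+\cE(\alpha_r)+3m\bigr)+O(k\log k),
\]
where $\alpha_r$ is embedded in $\CC$ by means of $v$.

\medskip
Now add these inequalities with the weights $[L_v:\QQ_v]/[L:\QQ]$. The terms $\lg|A'(\alpha_r)|_v$ add up to $-\frac1N\lg|\disc A|$, and the terms $\cE(\alpha_r)$ add up to $E$. The product formula gives
\[
\Bigl(\frac1N\lg|\disc A|-E-3m\Bigr)\Sigma\ \le\ \Bigl(1+\frac4n\Bigr)Kk+O(k\log k).
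\]
As $k\to\infty$, we have $\limsup Kk/\Sigma\le nN/D=\theta n$. Therefore
\[
\frac1N\lg|\disc A|\le\theta(n+4)+E+3m,
\]
and \eqref{eq:E} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conditional}]
By Theorem~\ref{thm:main}, every irreducible factor of $G_n$ has $\lg N=(1+o(1))n$. The hypothesis and Theorem~\ref{thm:disc} then give $\theta\ge\delta-o(1)$, uniformly over the factors. The values of $\theta$ add up to $1$, so the number of factors is at most $1/\delta+o(1)$. Being an integer, it is at most $1/\delta$ for large $n$.
\end{proof}

\subsection{Additional questions}

\begin{enumerate}
\item Is the number of irreducible factors of $G_n$ bounded by a power of $n$? A better estimate for $E$ would improve Theorem~\ref{thm:main}, but the inequality $\lfloor g^2/4\rfloor\le n(E+8)$ cannot bring the error in the exponent below $\sqrt n$.
\item Does $|\disc A|\ge N^{\delta N}$ hold for the factors of Gleason polynomials of large period, with a fixed $\delta>0$? This is all that Corollary~\ref{cor:conditional} requires.
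\item Does each irreducible factor of $G_n$ have as many real roots as it has irreducible factors modulo $2$? By \cite{BFKP}, this would follow from irreducibility.
\end{enumerate}

\appendix

\section{Proof of the energy inequality}\label{sec:appendix}

We prove Lemma~\ref{lem:energy}. For measures $\mu_1,\mu_2$ put
\[
[\mu_1,\mu_2]=\iint\log|z-\zeta|\,d\mu_1(z)\,d\mu_2(\zeta).
\]
The signed measure $\eta=\sigma-\omega_F$ has compact support, total mass $0$, and a continuous potential $h$, whose Laplacian is $2\pi\eta$. Green's formula gives
\[
\int\phi\,d\eta=-\frac1{2\pi}\int\nabla\phi\cdot\nabla h,\qquad\frac1{2\pi}\int|\nabla h|^2=-[\eta,\eta].
\]
By Cauchy--Schwarz, it is enough to bound $-[\eta,\eta]$.

We have $[\sigma_{w_i,r},\sigma_{w_i,r}]=\log r$. For $i\ne k$, subharmonicity gives $[\sigma_{w_i,r},\sigma_{w_k,r}]\ge\log|w_i-w_k|$. Together with \eqref{eq:potential}, this yields
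\begin{align*}
-[\eta,\eta]&=-[\sigma,\sigma]+2[\sigma,\omega_F]-[\omega_F,\omega_F]\\
&\le\frac{\log(1/r)}l-\frac{\log\Delta}{l^2}+\frac{2\log3+1/2}{d}.
\end{align*}
Since $2\log3+1/2<3$, the lemma follows.\qed

\begin{thebibliography}{99}

\bibitem{BCLQ}
M.~Baker, A.~Chen, S.~Li, and M.~Qian.
\newblock Necklaces, permutations, and periodic critical orbits for quadratic polynomials.
\newblock arXiv:2508.12924.

\bibitem{BG}
R.~L. Benedetto and V.~Goksel.
\newblock Misiurewicz polynomials and dynamical units, Part I.
\newblock arXiv:2201.07868.

\bibitem{Trends}
R.~Benedetto et al.
\newblock Current trends and open problems in arithmetic dynamics.
\newblock arXiv:1806.04980.

\bibitem{Bost}
J.-B. Bost.
\newblock Algebraic leaves of algebraic foliations over number fields.
\newblock {\em Publ. Math. IH\'ES}, 93:161--221, 2001.

\bibitem{Bousch}
T.~Bousch.
\newblock {\em Sur quelques probl\`emes de dynamique holomorphe}.
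\newblock Thesis, Universit\'e de Paris-Sud, Orsay, 1992.

\bibitem{BEK}
X.~Buff, A.~L. Epstein, and S.~Koch.
\newblock Rational maps with a preperiodic critical point.
\newblock arXiv:1806.11221.

\bibitem{BFKP}
X.~Buff, W.~Floyd, S.~Koch, and W.~Parry.
\newblock Factoring Gleason polynomials modulo 2.
\newblock {\em J. Th\'eor. Nombres Bordeaux}, 34(3):787--812, 2022.

\bibitem{BT}
X.~Buff and Tan Lei.
\newblock The quadratic dynatomic curves are smooth and irreducible.
\newblock In {\em Frontiers in Complex Dynamics}. Princeton University Press, 2014.

\bibitem{Dobrowolski}
E.~Dobrowolski.
\newblock On a question of Lehmer and the number of irreducible factors of a polynomial.
\newblock {\em Acta Arith.}, 34:391--401, 1979.

\bibitem{FRL}
C.~Favre and J.~Rivera-Letelier.
\newblock \'Equidistribution quantitative des points de petite hauteur sur la droite projective.
\newblock {\em Math. Ann.}, 335:311--361, 2006.

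\bibitem{Goksel}
V.~Goksel.
\newblock A note on Misiurewicz polynomials.
\newblock {\em J. Th\'eor. Nombres Bordeaux}, 32(2):373--385, 2020.

\bibitem{GS}
J.~Graczyk and G.~\'Swi\c{a}tek.
\newblock Harmonic measure and expansion on the boundary of the connectedness locus.
\newblock {\em Invent. Math.}, 142:605--629, 2000.

\bibitem{Levin}
G.~Levin.
\newblock On an analytic approach to the Fatou conjecture.
\newblock {\em Fund. Math.}, 171:177--196, 2002.

\bibitem{Milnor}
J.~Milnor.
\newblock Arithmetic of unicritical polynomial maps.
\newblock In {\em Frontiers in Complex Dynamics}. Princeton University Press, 2014.

\bibitem{Morton}
P.~Morton.
\newblock On certain algebraic curves related to polynomial maps.
\newblock {\em Compositio Math.}, 103:319--350, 1996.

\bibitem{MS}
P.~Morton and J.~H. Silverman.
\newblock Periodic points, multiplicities, and dynamical units.
\newblock {\em J. Reine Angew. Math.}, 461:81--122, 1995.

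\bibitem{Ramadas}
R.~Ramadas.
\newblock Moduli spaces of quadratic maps: arithmetic and geometry.
\newblock arXiv:2205.07349.

\bibitem{Smirnov}
S.~Smirnov.
\newblock Symbolic dynamics and Collet--Eckmann conditions.
\newblock {\em Internat. Math. Res. Notices}, (7):333--351, 2000.

\bibitem{Tsujii}
M.~Tsujii.
\newblock A simple proof for monotonicity of entropy in the quadratic family.
\newblock {\em Ergodic Theory Dynam. Systems}, 20:925--933, 2000.

\end{thebibliography}

\end{document}
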